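# Overconvergence of the $p$-adic cohomology of shtukas and the crystalline Langlands parametrization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a split reductive group over the function field of a curve of characteristic $p$. We show that the $p$-adic cohomology sheaves of the stacks of $G$-shtukas, with any level and any number of legs, are unions of overconvergent isocrystals. We deduce a canonical decomposition of the space of cusp forms indexed by $\widehat G$-valued overconvergent $F$-isocrystals. This is the $p$-adic version of V. Lafforgue's theorem expected by Kedlaya and Xu.

## 1. Introduction

We begin with the consequence for cusp forms on a semisimple group. The general statements, including those on shtukas, are in section 2.

### 1.1. A simplified setting

Let $X$ be a smooth projective geometrically connected curve over $k=\mathbb F_q$, of characteristic $p$, with function field $F$ and adèles $\mathbb A$. Let $N\subset X$ be a finite subscheme and $U=X-N$. Let $G$ be split semisimple, and let $K_N\subset G(\mathbb A)$ be the principal congruence subgroup of level $N$.

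For $\ell\ne p$, V. Lafforgue [Laf] decomposed the $\overline{\mathbb Q}_\ell$-valued cusp forms on $G(F)\backslash G(\mathbb A)/K_N$ according to $\ell$-adic Langlands parameters. The decomposition comes from excursion operators, which are built from the $\ell$-adic cohomology of shtukas.

For $\ell=p$, local systems are replaced by overconvergent $F$-isocrystals. Abe [Abe] established the correspondence for $\mathrm{GL}_n$ in this setting. The problem of doing the same for V. Lafforgue's construction is posed in the introduction of [KX].

### 1.2. Main result (semisimple case)

**Theorem 1.1.** *The $p$-adic cohomology of shtukas defines excursion operators on cusp forms. They give a canonical decomposition into Hecke modules*
$$C^{\rm cusp}(G(F)\backslash G(\mathbb A)/K_N,\overline{\mathbb Q}_p)=\bigoplus_\sigma\mathfrak H_\sigma ,$$
*where $\sigma$ runs over the semisimple $\widehat G$-valued overconvergent $F$-isocrystals on $U$. At every place of $U$, the Satake parameter of $\mathfrak H_\sigma$ is the semisimplified Frobenius class of $\sigma$.*

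### 1.3. Remarks

**Remark 1.2.** The main geometric statement is Theorem 2.3: the cohomology sheaves are unions of overconvergent isocrystals on the whole of $U^I$. Stacks of shtukas are not proper, so the general theory only gives unions of constructible objects.

**Remark 1.3.** The $\ell$-adic proofs use stalks at geometric generic points and specialization maps between strict henselizations. Abe's formalism concerns spaces of finite type and does not provide these. We work with closed points and open immersions instead. We first prove a projection formula for open immersions, and then deduce overconvergence by an exterior power argument.

### 1.4. Structure of this paper

Section 2 states the main theorems. Sections 3 and 4 prove overconvergence. Section 5 identifies the unramified Hecke operators with excursion operators. Section 6 constructs the parameters and finds them in the cohomology. The appendix lists the facts (A1)–(A5) on arithmetic $\mathscr D$-modules that we use, and computes a local term.

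## 2. Notations and main theorems

From now on $G$ is any split connected reductive group over $k$. Put $L=\overline{\mathbb Q}_p$, with residue field $\bar k\supset k$, and fix $q^{1/2}\in L$. The dual group $\widehat G$ is taken over $L$.

Fix a torsion-free discrete cocompact subgroup $\Xi\subset Z_G(F)\backslash Z_G(\mathbb A)$. Write
$$C_c=C_c(G(F)\backslash G(\mathbb A)/K_N\Xi,L),$$
and let $C^{\rm cusp}\subset C_c$ be the finite-dimensional subspace of cusp forms. Hecke operators act by $T(h)f(g)=\int h(g')f(gg')\,dg'$. For a place $v$ of $U$, let $h_{V,v}$ be the spherical function whose Satake transform is the character of $V\in\operatorname{Rep}\widehat G$.

### 2.1. Reminder on isocrystals

**2.1.1.** For a variety $Y$, let $\operatorname{Con}(Y)$ be the category of constructible arithmetic $\mathscr D$-modules with coefficients in $L$, without a specified Frobenius structure. A *sheaf* is an object of $\operatorname{Ind}\operatorname{Con}(Y)$. It is the union of its constructible subsheaves.

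For $Y$ smooth, a *lisse* object is an overconvergent isocrystal which is a subquotient of one admitting a Frobenius structure. Lisse objects form a full subcategory of $\operatorname{Con}(Y)$.

**2.1.2.** Fix $u\in U(\bar k)$. Let $\omega$ be the fibre functor at $u$ on lisse objects, and let $\pi(U)$ be its Tannakian group. Let $\operatorname{Frob}$ be the $q$-Frobenius of $U$.

The Weil group $\Gamma$ consists of pairs $(n,\gamma)$, where $n\in\mathbb Z$ and $\gamma:\omega\simeq\omega\circ(\operatorname{Frob}^*)^n$ is a tensor isomorphism. Torsors under affine group schemes over $L$ have $L$-points [Wib], so $\Gamma$ is an extension of $\mathbb Z$ by $\pi(U)(L)$. Overconvergent $F$-isocrystals are the representations of $\Gamma$ which are algebraic on $\pi(U)$ ([Abe, §2.4], [KX, §2.1]). A place $v$ of $U$ gives a conjugacy class $\operatorname{Frob}_v\subset\Gamma$.

A *parameter* is a homomorphism $\sigma:\Gamma\to\widehat G(L)$ which is algebraic on $\pi(U)$. Up to conjugation, this is a $\widehat G$-valued overconvergent $F$-isocrystal on $U$. It is *semisimple* if its image has reductive Zariski closure.

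**2.1.3.** Let $\Omega\subset U$ be a dense open and $I$ a finite set. A lisse object on $\Omega^I$ is *decomposable* if it is a subquotient of a finite sum of external products of lisse objects on $\Omega$. These objects form $\operatorname{Rep}(\pi(\Omega)^I)$. In particular each is an iterated extension of external products. Write $\operatorname{Frob}_i$ for Frobenius on the $i$-th factor.

**Theorem 2.1** (Drinfeld's lemma; Kedlaya–Xu [KX, §2.2]). *A lisse object $\mathcal E$ on $\Omega^I$ with commuting isomorphisms $\operatorname{Frob}_i^*\mathcal E\simeq\mathcal E$, $i\in I$, is decomposable.*

### 2.2. Reminder on shtukas and Satake sheaves

**2.2.1.** Xu and Zhu [XZ, §3] prove that the equivariant holonomic modules on the affine Grassmannian $\mathrm{Gr}$ form a tensor category equivalent to $\operatorname{Rep}\widehat G$. Convolution is computed by fusion, and the irreducible representation $V_\lambda$ corresponds to the intersection complex of $\mathrm{Gr}_{\le\lambda}$.

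We use this theorem in the form of [Laf, Théorème 1.17]. For $W\in\operatorname{Rep}\widehat G^I$ and an ordered partition $(I_1,\dots,I_m)$ of $I$, there is an object $\mathcal S_{I,W}^{(I_1,\dots,I_m)}$ on the iterated local Hecke stack over $X^I$, perverse relative to $X^I$. It is functorial in $W$. It is compatible with fusion and with the proper maps forgetting intermediate modifications. For $W=\boxtimes W_a$ it is the twisted product of the $\mathcal S_{I_a,W_a}$.

The passage to this form is the usual one. The convolution of the twisted product is locally acyclic over $X^I$. It is therefore the intermediate extension from the locus of distinct legs, where the order plays no role.

We use three conventions.

- The intersection complexes carry their Frobenius structures of weight $0$.
- The Koszul sign for exchanging $\mathcal S_{V_\lambda}$ and $\mathcal S_{V_{\lambda'}}$ is always multiplied by $(-1)^{\langle2\rho,\lambda\rangle\langle2\rho,\lambda'\rangle}$.
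- The type of a modification $E\dashrightarrow E'$ is the position of $E'$ relative to $E$.

**2.2.2.** The stack $\mathrm{Sht}^{(I_1,\dots,I_m)}_{I,W}$ classifies chains
$$E_0\dashrightarrow\cdots\dashrightarrow E_m={}^\tau E_0$$
of $G$-bundles with level $N$ structure, with modifications bounded by $W$. Let $\mathfrak p$ be its map to $U^I$. The Harder–Narasimhan truncations $\mathrm{Sht}^{\le\mu}/\Xi$ are separated Deligne–Mumford stacks of finite type. They map smoothly to finite type truncations of the local Hecke stack ([Var], [Laf, §2]). We pull back $\mathcal S_{I,W}$ and define a sheaf on $U^I$ by
$$\mathcal H^j_{I,W}=\varinjlim_\mu R^j\mathfrak p^{\le\mu}_!\mathcal S_{I,W}.$$
It does not depend on the partition. If $W$ is an external product of minuscule representations, its stalks are, up to shift and twist, compactly supported rigid cohomology groups of smooth stacks of shtukas (see [AL] for the comparison).

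The partial Frobenius morphism sends a chain to $E_1\dashrightarrow\cdots\dashrightarrow E_m\dashrightarrow{}^\tau E_1$. It is a universal homeomorphism and changes truncations by a bounded amount. On the product of the local Hecke stacks, it induces Frobenius on the factor $I_1$ and the identity on the others. Hence it pulls Satake sheaves back to Satake sheaves.

The constructions of [Laf, §§3–4] use only these geometric facts, 2.2.1, base change, and invariance under universal homeomorphisms. By (A1) they apply here. For fixed $j$, which we drop from the notation, they give the following.

- **(H1)** The assignment $W\mapsto\mathcal H_{I,W}$ is an $L$-linear functor.
- **(H2)** For $\zeta:I\to J$ there are natural isomorphisms $\Delta_\zeta^*\mathcal H_{I,W}\simeq\mathcal H_{J,W^\zeta}$, compatible with composition. Here $\Delta_\zeta:U^J\to U^I$ is the induced map, and $W^\zeta$ is the restriction along $\widehat G^J\to\widehat G^I$.
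- **(H3)** There are natural commuting isomorphisms $F_i:\operatorname{Frob}_i^*\mathcal H_{I,W}\simeq\mathcal H_{I,W}$. Under (H2), $F_b$ corresponds to $\prod_{\zeta(i)=b}F_i$ for $b\in J$.

We call any collection of sheaves with (H1)–(H3) a *system*. For shtukas we also have $\mathcal H^0_{\emptyset,\mathbf 1}=C_c$ and $\mathcal H^j_{\emptyset,\mathbf 1}=0$ for $j\neq0$.

### 2.3. Main statements

**Definition 2.2.** A sheaf on $U^I$ is *ind-decomposable* if it is the union of its decomposable lisse subobjects.

**Theorem 2.3.** *Every sheaf $\mathcal H^j_{I,W}$ is ind-decomposable. Its fibre at $(u,\dots,u)$ carries an action of $\Gamma^I$, algebraic on $\pi(U)^I$, functorial in $W$ and compatible with fusion.*

In section 6 this action gives excursion operators $\Theta(f;\gamma_1,\dots,\gamma_n)$ on all the $\mathcal H^j_{I,W}$. Here $\gamma_i\in\Gamma$, and $f\in\mathcal O(\widehat G^n)$ is invariant under simultaneous conjugation.

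**Theorem 2.4.** *The excursion operators on $C_c$ commute with each other and with $C_c(K_N\backslash G(\mathbb A)/K_N,L)$. They preserve $C^{\rm cusp}$. There is a unique decomposition*
$$C^{\rm cusp}=\bigoplus_\sigma\mathfrak H_\sigma$$
*into subspaces stable under these operators, indexed by conjugacy classes of semisimple parameters, such that the only eigenvalue of $\Theta(f;\gamma_1,\dots,\gamma_n)$ on $\mathfrak H_\sigma$ is $f(\sigma(\gamma_1),\dots,\sigma(\gamma_n))$. For each place $v$ of $U$, the operator $T(h_{V,v})$ acts on $\mathfrak H_\sigma$ by $\operatorname{tr}_V\sigma(\operatorname{Frob}_v)$.*

Let $\mathfrak m_\sigma$ be the ideal of excursion operators generated by the differences $\Theta(f;(\gamma_i))-f((\sigma(\gamma_i)))$. Let $W_\sigma$ be the isocrystal with partial Frobenius structures given by $\Gamma^I\to\widehat G^I(L)\to\mathrm{GL}(W)$.

**Theorem 2.5.** *Let $\sigma$ be a semisimple parameter whose centralizer is the centre $\widehat Z$ of $\widehat G$. Let $W$ be trivial on the diagonal copy of $\widehat Z$. Then*
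$$\mathcal H^0_{I,W}/\mathfrak m_\sigma\simeq(C_c/\mathfrak m_\sigma)\otimes W_\sigma,\qquad \mathcal H^j_{I,W}/\mathfrak m_\sigma=0\quad(j\ne0).$$
*The space $C_c/\mathfrak m_\sigma$ is finite-dimensional. It is nonzero if $\mathfrak H_\sigma\ne0$.*

### 2.4. Relation with the literature

**2.4.1.** The existence of a parameter matching a given Hecke eigensystem can already be obtained indirectly. One applies Drinfeld's theorem on pro-semisimple completions [Dri] to the parameters of [Laf]. That route uses the correspondences of L. Lafforgue and Abe for $\mathrm{GL}_n$, and it says nothing about the $p$-adic cohomology of $G$-shtukas. Our proofs use neither those correspondences nor the Arthur–Selberg trace formula.

By the last assertion of Theorem 2.4, our parameters are companions of the $\ell$-adic ones, normalized by the same Satake parameters. We do not compare the two decompositions inside a single Hecke eigenspace.

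**2.4.2.** The $\ell$-adic analogue of Theorem 2.3 is due to Xue [Xue2]. Using the Eichler–Shimura relations to reach Drinfeld's lemma goes back to [Laf, §8] and [Xue2]. Inverting a comparison map by the Zorro identity is also Xue's method. Salmon [Sal] and Eteve–Xue [EX] applied it to nearby cycles, and 4.2 uses their arrangement of three groups of legs.

Lemma 3.1 and the proof of Theorem 2.5 follow a construction of Drinfeld, developed in [LZ]. Section 5 is the $p$-adic counterpart of [Laf, §6], where Bott–Samelson resolutions are also used.

## 3. Application of Drinfeld's lemma

In sections 3 and 4, $(\mathcal H_{I,W})$ is an arbitrary system. We may replace $k$ by an extension of degree $n$ and each $F_i$ by $F_i^n$. This changes neither the sheaves nor the statements to be proved. We call this *enlarging $k$*.

### 3.1. Eichler–Shimura relations

**Lemma 3.1.** *Let $h$ be an $L$-linear functor from $\operatorname{Rep}\widehat G$ to sheaves on a variety, or to vector spaces. Let $\Sigma$ be a set. Suppose that each $\gamma\in\Sigma$ gives automorphisms $\gamma_V$ of $h(V\otimes V')$, natural in $V$ and $V'$. Suppose that on $h(V\otimes V'\otimes V'')$ we have*
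$$\gamma_{V\otimes V'}=\gamma_V\gamma_{V'},\qquad\gamma_V\gamma'_{V'}=\gamma'_{V'}\gamma_V .$$
*Put $A=\bigoplus_{V\ \rm irreducible}h(V)\otimes V^*$, so that $h(V)=(A\otimes V)^{\widehat G}$.*

*Then there are a commutative $\widehat G$-stable subalgebra $R\subset\operatorname{End}(A)$ and elements $g_\gamma\in\widehat G(R)$, whose coordinates generate $R$, such that $\gamma_V$ is induced by $V(g_\gamma)$. Each map $g_\gamma:\operatorname{Spec}R\to\widehat G$ is equivariant for conjugation.*

*Proof.* A natural automorphism of $V'\mapsto(A\otimes V\otimes V')^{\widehat G}$ is an equivariant automorphism of $A\otimes V$. Thus $\gamma_V$ is a matrix with entries in $\operatorname{End}(A)$. The second identity says that all these entries commute. Let $R$ be the algebra they generate. The first identity says that $(\gamma_V)_V$ is a tensor automorphism of $V\mapsto R\otimes V$, that is, a point of $\widehat G(R)$. The equivariance of the matrices gives the remaining assertions. ∎

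For $x\in U(k)$, put $\mathcal K=\mathcal H_{I\sqcup\{1,2\},W\boxtimes V\boxtimes V^*}|_{U^I\times(x,x)}$. Define
$$S_{V,x}:\ \mathcal H_{I,W}\xrightarrow{\rm coev}\mathcal K\xrightarrow{F_1}\mathcal K\xrightarrow{\rm ev}\mathcal H_{I,W}.$$
Only the two new legs are involved, so $S_{V,x}$ is an endomorphism of the system. In particular it commutes with all the $F_i$ and all the $S_{V',x'}$.

Apply Lemma 3.1 to $h(V)=\mathcal H_{I\sqcup\{0\},W\boxtimes V}|_{U^I\times x}$, with $\gamma$ the partial Frobenius. We get $S_{V,x}=\operatorname{tr}_V(g_\gamma)$. Hence $V\mapsto S_{V,x}$ is a homomorphism on the representation ring.

Now let $W=\boxtimes W_i$ and $r_i=\dim W_i$. Apply the same description with $I-\{i\}$ in place of $I$. Cayley–Hamilton for $W_i(g_\gamma)$ gives the relation of [Laf, §7]:
$$\sum_{a=0}^{r_i}(-1)^aS_{\wedge^aW_i,x}F_i^{\,r_i-a}=0\quad\text{on }\mathcal H_{I,W}|_{x_i=x}.\tag{3.1}$$
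The coefficient $S_{\wedge^{r_i}W_i,x}$ is invertible, with inverse given by the dual character.

### 3.2. Restriction to a product of open curves

Fix an irreducible $W$, a subset $J\subset I$ and $y\in U(k)^{I-J}$. Put $\mathcal H=\mathcal H_{I,W}|_{U^J\times y}$.

For $z\in U(k)^J$, let $\mathbb S_z\subset\operatorname{End}(\mathcal H)$ be the algebra generated by the $S_{V,z_i}$, $i\in J$. It is commutative and finitely generated. For $\mathcal B\subset\mathcal H$ and $m\in\mathbb Z$, let $F_i^m\mathcal B\subset\mathcal H$ be the image of $(\operatorname{Frob}_i^*)^m\mathcal B$.

The first lemma is standard; compare [Laf, Lemme 8.12].

**Lemma 3.2.** *Let $Z\subsetneq U^J$ be closed, with $\operatorname{Frob}_i(Z)\subset Z$ for every $i$. Then $Z$ misses $\Omega^J$ for some dense open $\Omega\subset U$.*

*Proof.* Otherwise some component of $Z$ dominates every factor. Its generic point $(z_i)$ has transcendental coordinates. Over its residue field, $Z$ contains the product of the infinite sets $\{\operatorname{Frob}^mz_i\}_{m\geq0}$. This product is Zariski dense, a contradiction. ∎

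**Lemma 3.3.** *A constructible subsheaf $\mathcal B\subset\mathcal H$ which is generically zero vanishes on $\Omega^J$ for some dense open $\Omega$.*

*Proof.* Let $Z$ be the closure of its support. Suppose that some geometric component of $Z$ dominates every factor. Choose such a component $Z_0$ of maximal dimension.

By Lemma 3.2, the orbit of $Z_0$ under some $\operatorname{Frob}_i$ is infinite. If $\operatorname{Frob}_i^m(Z_0)\subset Z$, then it is a component of $Z$, by maximality. So this inclusion holds for only finitely many $m$.

Choose a smooth dense open $Z_0^\circ\subset Z_0$ on which $\mathcal B$ is lisse and nonzero, and a point $z\in Z_0^\circ(\bar k)$. After enlarging $k$, the point $z$ is rational and $\operatorname{Frob}_i^m(Z_0)\not\subset Z$ for all $m\geq1$. Then
$$\mathcal B'=\sum_{m=1}^{r_i}\mathbb S_z\,F_i^m\mathcal B$$
vanishes on a dense open of $Z_0$.

On the other hand, (3.1) gives $\mathcal B_z\subset\mathcal B'_z$. By Lemma A.1, the quotient $\mathcal B/(\mathcal B\cap\mathcal B')$ also vanishes on a dense open of $Z_0$. Hence so does $\mathcal B$, a contradiction. ∎

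**Proposition 3.4.** *Every constructible $\mathcal B\subset\mathcal H$ is contained in a constructible $\mathcal B'\subset\mathcal H$ which is lisse and decomposable on $\Omega^J$, for some dense open $\Omega$.*

*Proof.* A sheaf $\mathcal M$ has a generic germ $\mathcal M_\eta$. It is an ind-object of the colimit of the categories of lisse objects on dense opens of $U^J$. We say that it is *defined over* an open $Y$ if all its finite rank subobjects come from lisse objects on $Y$. By (A3) these extensions are unique, they glue, and their existence passes to subquotients.

*Step 1: finite generation.* Enlarge $k$ and choose a rational point $z$ near which $\mathcal B$ is lisse. Put
$$\mathcal M=\sum_{m\in\mathbb Z^J}\mathbb S_zF^m\mathcal B,\qquad\mathcal B_1=\sum_{0\le m_i<r_i}F^m\mathcal B .$$
By (3.1), the inclusions
$$F_i^{r_i}\mathcal B\subset\sum_{m=0}^{r_i-1}\mathbb S_zF_i^m\mathcal B,\qquad\mathcal B\subset\sum_{m=1}^{r_i}\mathbb S_zF_i^m\mathcal B$$
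hold on stalks at $z$. Their left sides are lisse near $z$, so they hold generically by Lemma A.1. Translating them by the $F^m$ gives $\mathcal M_\eta=\mathbb S_z\mathcal B_{1,\eta}$.

*Step 2: extension of the germ.* It follows that $\mathcal M_\eta$ is defined over any dense open on which $\mathcal B_1$ is lisse. The complement of the largest open over which it is defined is stable under every $\operatorname{Frob}_i$. By Lemma 3.2, $\mathcal M_\eta$ extends to a union $\mathcal L$ of lisse objects on some $\Omega^J$. The actions of $\mathbb S_z$ and of the $F_i$ extend to $\mathcal L$.

A fibre of $\mathcal L$ is a finitely generated $\mathbb S_z$-module. For an ideal $\mathfrak a\subset\mathbb S_z$ of finite codimension, $\mathcal L/\mathfrak a\mathcal L$ therefore has finite rank. It is decomposable by Theorem 2.1. Krull's theorem gives $\bigcap_{\mathfrak a}\mathfrak a\mathcal L=0$. So every lisse subobject of $\mathcal L$ embeds in some $\mathcal L/\mathfrak a\mathcal L$, and is decomposable.

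*Step 3: comparison with $\mathcal M$.* By (A3), the identification of germs extends uniquely to a map $\theta:\mathcal M|_{\Omega^J}\to\mathcal L$. It commutes with $\mathbb S_z$ and the $F_i$.

The cokernel of $\theta$ is generically zero and is generated over $\mathbb S_z$ by a constructible subsheaf. Its support is thus not dense, and it is stable under the $\operatorname{Frob}_i$. By Lemma 3.2 we may shrink $\Omega$ so that $\theta$ is surjective.

Choose a lisse $\mathcal E\subset\mathcal L$ containing $\theta(\mathcal B)$, and let $j:\Omega^J\to U^J$ be the inclusion. The kernel of $\mathcal M\to R^0j_*(\mathcal L/\mathcal E)$ contains $\mathcal B$ and maps onto $\mathcal E$ over $\Omega^J$. Some constructible subsheaf $\mathcal B'$ of this kernel has the same two properties.

The kernel of $\mathcal B'\to R^0j_*\mathcal E$ is generically zero. By Lemma 3.3, after shrinking $\Omega$ once more, $\mathcal B'|_{\Omega^J}\simeq\mathcal E|_{\Omega^J}$. ∎

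## 4. Overconvergence

Put $Y=U^I$ and $\mathcal H=\mathcal H_{I,W}$. Fix a dense open $j:Y^\circ\to Y$ and $\mathcal N\in\operatorname{Con}(Y^\circ)$. The main step is the following projection formula.

**Proposition 4.1.** *The canonical map $\mathcal H\otimes R^0j_*\mathcal N\to R^0j_*(j^*\mathcal H\otimes\mathcal N)$ is an isomorphism.*

It suffices to check this at each $s\in Y(\bar k)$. We enlarge $k$ so that $s$ is rational.

### 4.1. Base change

For a sheaf $\mathcal K$ on $Y^n$, put
$$\Lambda^m_n(\mathcal K)=\Big(R^m(j\times1)_*\big(\mathcal K|_{Y^\circ\times Y^{n-1}}\otimes\operatorname{pr}_1^*\mathcal N\big)\Big)_{(s,\dots,s)}.$$
These form a cohomological functor which commutes with filtered colimits.

Let $g:Y^{n'}\to Y^n$ preserve the first coordinate and the base point. Base change gives maps $g^*:\Lambda^m_n(\mathcal K)\to\Lambda^m_{n'}(g^*\mathcal K)$, compatible with composition. One such morphism is $\iota:y\mapsto(y,s,\dots,s)$.

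**Lemma 4.2.** *Let $I'$ be the disjoint union of $n$ copies of $I$, and let $\mathcal K=\mathcal H_{I',W'}$. Then $\iota^*:\Lambda^m_n(\mathcal K)\to\Lambda^m_1(\iota^*\mathcal K)$ is an isomorphism for every $m$.*

*Proof.* The class of sheaves with this property is closed under extensions and filtered colimits. Membership depends only on a Zariski neighbourhood of the base point $s'\in U^{I'}$. By the Künneth formula, the class contains all external products.

We may take $W'$ irreducible. For $J\subset I'$, let $T_J$ be the locus where $x_i\ne s'_i$ exactly for $i\in J$. The sheaf $\mathcal K$ has a finite filtration whose graded pieces are the extensions by zero of the $\mathcal K|_{T_J}$.

Apply Proposition 3.4 on the closure $U^J$ of $T_J$. It shows that $\mathcal K|_{T_J}$ is a filtered union of constructible sheaves, each of which is lisse and decomposable on some $T_J\cap\Omega^J$. On the neighbourhood $\prod_i(\Omega\cup\{s'_i\})$ of $s'$, the extension by zero of such a sheaf is an iterated extension of external products. So it belongs to the class. ∎

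### 4.2. "Zorro lemma" argument

*Proof of Proposition 4.1.* Write $\Lambda_n=\Lambda^0_n$. For any sheaf $\mathcal K$ on $Y^n$ there is a product map
$$\mu_{\mathcal K}:\mathcal K_{(s,\dots,s)}\otimes(R^0j_*\mathcal N)_s\to\Lambda_n(\mathcal K).$$
It is natural in $\mathcal K$ and compatible with the maps $g^*$. We must show that $\mu_{\mathcal H}$ is bijective. For the sheaf $\operatorname{pr}_2^*\mathcal H$ on $Y^2$, the map $\mu_{\operatorname{pr}_2^*\mathcal H}$ is bijective by the Künneth formula.

Let $\Delta:Y\to Y^2$ be the diagonal, and put
$$\Delta_{12}(y,y')=(y,y,y'),\qquad\Delta_{23}(y,y')=(y,y',y').$$
Take $\mathcal K=\mathcal H_{I\sqcup I\sqcup I,\,W\boxtimes W^*\boxtimes W}$. Coevaluation and evaluation give maps
$$c:\operatorname{pr}_1^*\mathcal H\to\Delta_{23}^*\mathcal K,\qquad e:\Delta_{12}^*\mathcal K\to\operatorname{pr}_2^*\mathcal H .$$
The composite $W\to W\otimes W^*\otimes W\to W$ is the identity. By (H1) and (H2),
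$$\Delta^*(e)\circ\Delta^*(c)=\mathrm{id}_{\mathcal H}.\tag{4.1}$$

Both $\mathcal K$ and $\Delta_{23}^*\mathcal K$ belong to the system, and they have the same restriction along $\iota$. By Lemma 4.2, the map $\Delta_{23}^*:\Lambda_3(\mathcal K)\to\Lambda_2(\Delta_{23}^*\mathcal K)$ is an isomorphism. We can therefore define
$$\beta:\ \Lambda_1(\mathcal H)\xrightarrow{c\,\circ\,\operatorname{pr}_1^*}\Lambda_2(\Delta_{23}^*\mathcal K)\xrightarrow{(\Delta_{23}^*)^{-1}}\Lambda_3(\mathcal K)\xrightarrow{e\,\circ\,\Delta_{12}^*}\Lambda_2(\operatorname{pr}_2^*\mathcal H).$$

Since $\Delta_{12}\Delta=\Delta_{23}\Delta$, equation (4.1) gives $\Delta^*\circ\beta=\mathrm{id}$. So $\Delta^*:\Lambda_2(\operatorname{pr}_2^*\mathcal H)\to\Lambda_1(\mathcal H)$ is surjective. Hence $\mu_{\mathcal H}=\Delta^*\circ\mu_{\operatorname{pr}_2^*\mathcal H}$ is surjective.

Each arrow defining $\beta$ is compatible with the product maps. The stalk of (4.1) at $s$ then gives $\beta\circ\mu_{\mathcal H}=\mu_{\operatorname{pr}_2^*\mathcal H}$. Hence $\mu_{\mathcal H}$ is injective. ∎

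### 4.3. Proof of Theorem 2.3

We may take $W$ irreducible. By Proposition 3.4, it suffices to treat a constructible $\mathcal B\subset\mathcal H$ whose restriction $\mathcal E$ to some $Y^\circ=\Omega^I$ is lisse and decomposable. We must find a decomposable lisse subobject of $\mathcal H$ containing $\mathcal B$.

Proposition 4.1 with $\mathcal N=\mathbf 1$ gives $\mathcal H=R^0j_*j^*\mathcal H$. Thus
$$\mathcal B\subset R^0j_*\mathcal E\subset\mathcal H .$$
By (A3), it remains to show that $\mathcal E$ extends to a decomposable lisse object on $U^I$.

Apply Proposition 4.1 with $\mathcal N=\mathcal E^\vee$. The inclusion $\mathcal E\subset j^*\mathcal H$ gives a map $\mathbf 1_Y\to\mathcal H\otimes R^0j_*\mathcal E^\vee$.

Let $C\simeq U$ be a coordinate axis whose other coordinates equal a fixed point of $\Omega(k)$, enlarging $k$ if necessary. Let $j_C:\Omega\to C$ be the inclusion, let $\mathcal E_C$ be the restriction of $\mathcal E$ to $C\cap Y^\circ$, and put $\mathcal Q=R^0j_{C*}\mathcal E_C^\vee$. Restriction and base change give
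$$t:\mathbf 1_C\to\mathcal H|_C\otimes\mathcal Q .$$
Over $\Omega$, this is the coevaluation of $\mathcal E_C$ followed by its inclusion in $\mathcal H|_C$.

Let $r$ be the rank of $\mathcal E$. The $r$-th tensor power of $t$ induces
$$\mathbf 1_C\to(\mathcal H|_C)^{\otimes r}\otimes\textstyle\bigwedge^r\mathcal Q ,$$
which is injective over $\Omega$. By (A3), $\mathbf 1_C$ has no nonzero subobject with finite support. So this map is injective, and hence injective on every stalk. It follows that $\dim\mathcal Q_x\geq r$ for all $x\in C(\bar k)$. By (A4), $\mathcal E_C^\vee$ extends to a lisse object on $C$, and so does $\mathcal E_C$.

The map $\pi(\Omega)\to\pi(U)$ is faithfully flat by (A3). We have shown that its kernel acts trivially on $\mathcal E$ through each factor of $\pi(\Omega)^I$. So $\mathcal E$ is a representation of $\pi(U)^I$, as required.

Finally, $(n_i,\gamma_i)_{i\in I}\in\Gamma^I$ acts on the fibre by $\boxtimes\gamma_i$ followed by $\prod F_i^{n_i}$. The compatibilities follow from (H1)–(H3). ∎

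## 5. Hecke operators and partial Frobenius morphisms

We return to shtukas. Let $v$ be a place of $U$ of degree $d$, with residue field $k_v$ of cardinality $q_v$. Let $x\in U(k_v)$ lie above $v$. The system over $k_v$ gives an operator $S_{V,x}=\mathrm{ev}\circ F_1^d\circ\mathrm{coev}$ on $C_c$.

**Proposition 5.1.** *We have $S_{V,x}=T(h_{V,v})$ on $C_c$.*

*Proof.* We may take $V=V_\lambda$. Put $Z=\mathrm{Gr}_{\le\lambda}$ over $k_v$ and $n=\dim Z$. Let $\mathrm{Fr}$ be its $q_v$-Frobenius. Let $P=\mathcal S_V$, with Frobenius structure $\varphi:\mathrm{Fr}^*P\simeq P$. Let $P'$ be obtained from $\mathcal S_{V^*}$ by inverting modifications. Both $P$ and $P'$ are intersection complexes of $Z$.

*Step 1: creation and annihilation.* Consider pairs of modifications $M\dashrightarrow M'\dashrightarrow M''$ on the formal disc at $x$. Let $D$ be the locus where the composite is an isomorphism.

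By adjunction, the coevaluation $\mathbf 1\to\mathcal S_{V^*}*\mathcal S_V$ is a degree $0$ class with support in $D$. Trivializing $M'$ turns it into a class
$$c\in H^0_\Delta(Z\times Z,P'\boxtimes P)=\operatorname{Hom}(\mathbb DP',P).$$
The choice of the torsor to be trivialized does not matter, here or on shtukas. Indeed $\Delta^!(P'\boxtimes P)=\mathcal Hom(\mathbb DP',P)$ lies in degrees $\geq0$. So degree $0$ classes with this support are unchanged by passing to a torsor under a connected jet group.

The evaluation $\mathcal S_V*\mathcal S_{V^*}\to\mathbf 1$ is restriction to $D$ followed by integration. Trivializing $M=M''$, it is given by a pairing $e:P\otimes P'\to\omega_Z$, where $\omega_Z$ is the dualizing complex. Since $P$ and $P'$ are simple, $c$ and $e$ each lie in a one-dimensional space.

On shtukas with both legs at $x$, the inverse image of $D$ has one piece for each $E\in\mathrm{Bun}_{G,N}(k)$. Creation sends $f\in C_c$ to the class on $\mathrm{Sht}^{(2,1)}$ equal to $f(E)\,c$ along the piece of $E$. The value of annihilation at $E$ is obtained by restricting to the corresponding copy of $Z$ in $\mathrm{Sht}^{(1,2)}$ and applying $e$.

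*Step 2: partial Frobenius.* The operator $F_1^d$ is pullback along a map
$$\Phi:\mathrm{Sht}^{(1,2)}|_{(x,x)}\to\mathrm{Sht}^{(2,1)}|_{(x,x)}.$$
This map is the composite of $d$ partial Frobenius morphisms. Between two of them the legs are distinct, and we exchange the order of the modifications.

Trivialize $E$ over $\mathcal O_v$ and take the point $z\in Z$ of its piece. The first bundle of $\Phi(z)$ is $E$ modified at $x,\operatorname{Frob}x,\dots,\operatorname{Frob}^{d-1}x$ by $z$ and its successive Frobenius transforms. On the disc at $x$, the chain $\Phi(z)$ is
$$z\dashrightarrow\mathrm{triv}\dashrightarrow\mathrm{Fr}(z).$$
It lies in $D$ exactly when $z\in Z(k_v)$. In that case its first bundle is the Hecke translate $Ez$.

Consequently
$$(S_{V,x}f)(E)=\sum_{z\in Z(k_v)}a(z)f(Ez),$$
where $a(z)$ is the component at $z$ of the class obtained by pulling $c$ back along $(\mathrm{id},\mathrm{Fr})$, applying $\varphi$, exchanging the factors and applying $e$.

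Up to a scalar independent of $z$, this is the local term of $(P,\varphi)$ defined in A.2. By Lemma A.2, $a$ is proportional to the trace function of $P$. By (A5) this is the same as the $\ell$-adic trace function, which is $(-1)^nh_{V,v}$.

*Step 3: the scalar.* On the open orbit $Z^\circ$, the complexes $P$ and $P'$ are constant, with generators $b$ and $b'$ in degree $-n$. Choose them so that $c=[\Delta]\,b'\otimes b$. Write $e(b\otimes b')=\varepsilon\,[Z^\circ]$.

The composite $\mathcal S_V\to\mathcal S_V*\mathcal S_{V^*}*\mathcal S_V\to\mathcal S_V$ is the identity. Its stalk at $z\in Z^\circ$ is computed by pulling $c$ back along $z'\mapsto(z',z)$ and applying $e$. This map meets the diagonal transversally in one point, so $\varepsilon=1$.

The graph of $\mathrm{Fr}$ is also transversal to the diagonal. Moreover $\varphi(b)=q_v^{-n/2}b$, and with our sign convention $b$ and $b'$ are exchanged without a sign. Thus $a(z)=q_v^{-n/2}=h_{V,v}(z)$ for $z\in Z^\circ(k_v)$. Hence $a=h_{V,v}$. ∎

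## 6. Langlands parameters

### 6.1. Excursion operators

Fix $j$ and let $h(V)$ be the fibre of $\mathcal H^j_{\{0\},V}$ at $u$. By fusion, $h(V\otimes V')$ is the fibre of $\mathcal H^j_{\{1,2\},V\boxtimes V'}$ at $(u,u)$. Let $\Gamma$ act on it through the first leg.

By Theorem 2.3, Lemma 3.1 applies with $\Sigma=\Gamma$. We obtain $A$, $R$ and a homomorphism $\Gamma\to\widehat G(R)$, $\gamma\mapsto g_\gamma$. The fibre of $\mathcal H^j_{I,W}$ is $(A\otimes W)^{\widehat G}$, and $(\gamma_i)\in\Gamma^I$ acts on it by $W((g_{\gamma_i}))$. Define
$$\Theta(f;\gamma_1,\dots,\gamma_n)=f(g_{\gamma_1},\dots,g_{\gamma_n})\in R^{\widehat G}.$$
These operators commute with each other and with $\Gamma^I$. So they act on the sheaves $\mathcal H^j_{I,W}$, and in particular on $C_c$.

### 6.2. Proof of Theorem 2.4

Take $j=0$.

*Hecke operators.* An isomorphism between the fibre functors at $u$ and $x$ identifies $\Theta(\operatorname{tr}_V;\operatorname{Frob}_v)$ with $S_{V,x}$. By Proposition 5.1,
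$$\Theta(\operatorname{tr}_V;\operatorname{Frob}_v)=T(h_{V,v})\quad\text{on }C_c.\tag{6.1}$$

A general double coset $K_NgK_N$ gives finite étale correspondences on shtukas with legs in a dense open of $U$. They are compatible with the maps to the local Hecke stacks and with the partial Frobenius morphisms [Laf, §§2–4]. They thus define an endomorphism of the system over that open. It extends over $U$ by Theorem 2.3 and (A3), and so commutes with every excursion operator.

*Cusp forms.* Fix a place $v$ of $U$. A function in $C_c$ is cuspidal if and only if it generates a finite-dimensional module over the spherical Hecke algebra at $v$ [Laf, proof of Proposition 8.23]. This statement does not depend on the coefficient field of characteristic $0$. Hence the excursion operators preserve $C^{\rm cusp}$, which is the sum of their generalized eigenspaces.

*Parameters.* Let $\phi\neq0$ be an eigenvector in one of these spaces. Since $\phi\in A^{\widehat G}$, we can form the nonzero ring $R_\phi=R/\operatorname{Ann}(\phi)\simeq R\phi$.

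Choose a closed embedding $\widehat G\subset\mathrm{SL}(V)$. The space $A\otimes V$ is a direct sum of fibres of sheaves with two legs, with $\Gamma$ acting through the first. So $\pi(U)$ acts algebraically on it. The entries of $V(g_\gamma)\phi$, for $\gamma\in\pi(U)(L)$, are therefore regular functions of $\gamma$ with values in a finite-dimensional subspace of $R\phi$.

The group $\Gamma$ is generated by $\pi(U)(L)$ and one more element. Hence $R_\phi$ is a finitely generated $L$-algebra, and it has an $L$-point. The image of $(g_\gamma)$ at this point is a parameter $\sigma$. By construction, the eigenvalue of $\Theta(f;(\gamma_i))$ on $\phi$ is $f((\sigma(\gamma_i)))$.

Take a minimal parabolic subgroup containing the image of $\sigma$ and project to a Levi subgroup. This makes $\sigma$ semisimple and does not change the values of invariant functions. Those values determine a semisimple homomorphism up to conjugation ([Laf, Proposition 11.7], [BHKT, Theorem 4.5]). This gives the decomposition and its uniqueness.

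The operators $T(h_{V,v})$ are diagonalizable on cusp forms. The last assertion therefore follows from (6.1). ∎

### 6.3. Proof of Theorem 2.5

The image of $\sigma$ is generated by an algebraic subgroup and one element. We can thus choose $\gamma_1,\dots,\gamma_n$ whose images generate a Zariski dense subgroup of it.

The tuple $(\sigma(\gamma_i))\in\widehat G^n$ has closed orbit [Ric] and stabilizer $\widehat Z$. By Luna's slice theorem [Lun], the scheme-theoretic fibre of $\widehat G^n\to\widehat G^n/\!/\widehat G$ through this tuple is the orbit $\widehat G/\widehat Z$. So $A/\mathfrak m_\sigma A$ is an equivariant quasi-coherent module on $\widehat G/\widehat Z$. Let $A_\sigma$ be its fibre at the tuple. Taking invariants is exact, so
$$(A\otimes W)^{\widehat G}/\mathfrak m_\sigma=(A_\sigma\otimes W)^{\widehat Z}=A_\sigma^{\widehat Z}\otimes W .$$

For any $\gamma\in\Gamma$, the same argument applies to $(\gamma_1,\dots,\gamma_n,\gamma)$, and the two orbits are isomorphic under projection. Hence the coordinates of $g_\gamma$ act on $A_\sigma$ by those of $\sigma(\gamma)$. The right side is therefore $A_\sigma^{\widehat Z}\otimes W_\sigma$ as a representation of $\Gamma^I$. Taking $W=\mathbf 1$ shows that $A_\sigma^{\widehat Z}$ is $C_c/\mathfrak m_\sigma$ for $j=0$, and zero otherwise.

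By the main theorem of [Xue1] for $I=\emptyset$, the space $C_c$ is finitely generated over the spherical Hecke algebra at any place of $U$. This statement also does not depend on the coefficient field. By (6.1), $C_c/\mathfrak m_\sigma$ is finite-dimensional. If it were zero, Nakayama's lemma would give an element of $1+\mathfrak m_\sigma$ killing $C_c$. This is impossible if $\mathfrak H_\sigma\ne0$, since such an element fixes every common eigenvector in $\mathfrak H_\sigma$. ∎

## Appendix A. Arithmetic $\mathscr D$-modules

### A.1. Results used in the text

Write $D(Y)$ for Abe's category $D^b_{\rm hol}(Y/L)$ with geometric coefficients. We write $f^*,f_*$ for his $f^+,f_+$.

**(A1)** [Abe, §§1.1, 1.4, 1.5, 2.1–2.3]. The six operations exist on stacks of finite type over $k$ with finite diagonal. They satisfy base change and the projection formula for $f_!$, Verdier and Poincaré duality, and the Künneth formula
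$$(f\times1)_*(\mathcal K\boxtimes\mathcal K')\simeq f_*\mathcal K\boxtimes\mathcal K'.$$
Pullback by a universal homeomorphism is an equivalence. A finite extension of $k$ does not change $D(Y)$. Holonomic modules, the analogues of perverse sheaves, satisfy smooth descent and are defined on algebraic stacks.

**(A2)** [Abe, §1.3]. There is a constructible $t$-structure with noetherian heart $\operatorname{Con}(Y)$. The notations $R^mf_*$ and $R^mf_!$ refer to it, and are extended to sheaves by filtered colimits. Pullback, tensor product and extension by zero are exact. Stalks at points of $Y(\bar k)$ are finite-dimensional and detect zero objects. A constructible object on a reduced variety is lisse on a smooth dense open.

**(A3)** Let $Y$ be smooth, $j:Y^\circ\to Y$ a dense open, and $\mathcal E$ lisse on $Y$. Then $\mathcal E=R^0j_*j^*\mathcal E$. Indeed, by purity on the strata of the complement $i$, the complex $i^!\mathcal E$ lies in degrees $\geq2$. In particular $\mathcal E$ has no nonzero subobject which is generically zero. Moreover every lisse subobject of $j^*\mathcal E$ extends to a lisse subobject of $\mathcal E$ [Ked, Proposition 5.3.1].

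**(A4)** Let $j:C^\circ\to C$ be a dense open of a smooth curve, $\mathcal E$ lisse on $C^\circ$, and $x\in C-C^\circ$. Then $(R^0j_*\mathcal E)_x$ is the space of horizontal sections of $\mathcal E$ over the Robba ring at $x$ ([AM, §3.1], [Abe, §2.4]). Its dimension is at most the rank of $\mathcal E$. If equality holds, then $\mathcal E$ has constant local monodromy and extends over $x$ [Ked, Theorem 5.2.1].

**(A5)** [AC, §4.3]. The trace formula holds. The direct image of the constant object under a proper map from a smooth variety is a direct sum of shifts of simple holonomic modules. The Frobenius traces on the stalks of the intersection complex of a variety agree with their $\ell$-adic counterparts.

**Lemma A.1.** *Let $\mathcal E$ be lisse on a smooth geometrically connected variety, and let $\mathcal Q$ be a constructible quotient of $\mathcal E$. If one stalk of $\mathcal Q$ is zero, then $\mathcal Q$ is generically zero.*

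*Proof.* By (A3), the kernel agrees generically with a lisse subobject $\mathcal E'\subset\mathcal E$. Its image in $\mathcal E/\mathcal E'$ is generically zero, hence zero. So the lisse object $\mathcal E/\mathcal E'$ is a quotient of $\mathcal Q$. It has a zero stalk, so it vanishes. ∎

### A.2. Local terms on Schubert varieties

Let $Z$ be a projective variety over $k_v$, let $P\in D(Z)$, and let $\varphi:\mathrm{Fr}^*P\to P$ be a morphism. The identity of $P$ is a class in $H^0_\Delta(Z\times Z,\mathbb DP\boxtimes P)$. Pull it back along $(\mathrm{id},\mathrm{Fr})$, then apply $\varphi$ and the duality pairing. The result lies in
$$H^0_{Z(k_v)}(Z,\omega_Z)=\bigoplus_{z\in Z(k_v)}L .$$
Its components are the *local terms* $\mathrm{LT}_z(P,\varphi)$.

**Lemma A.2.** *Let $Z$ be the closure of an Iwahori orbit in $\mathrm{Gr}$ and $P$ its intersection complex. Then $\mathrm{LT}_z(P,\varphi)=\operatorname{tr}(\varphi\mid P_z)$ for every $z\in Z(k_v)$.*

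*Proof.* We use induction on $\dim Z$. Let $b:T\to Z$ be a Bott–Samelson resolution, and put $Q=b_*\mathbf 1$.

Under the Künneth formula and Poincaré duality, the class of $\mathrm{id}_Q$ is the class of the diagonal of $T$, with support enlarged to $T\times_ZT$. The duality pairing is the cup product followed by $b_*\omega_T\to\omega_Z$. The local terms of $Q$ are therefore obtained by intersecting the diagonal of $T$ with the graph of Frobenius and pushing forward. This intersection is transversal. By the trace formula,
$$\mathrm{LT}_z(Q)=\#\,b^{-1}(z)(k_v)=\operatorname{tr}(\mathrm{Fr}\mid Q_z).$$

By (A5) and equivariance, $Q$ is the direct sum of $P$ and of shifts of intersection complexes of smaller orbit closures. Write its Frobenius structure as a matrix for this decomposition. Both the local term and the trace are sums of contributions of the diagonal entries. Both are linear in these entries, change sign under a shift, and are unchanged by closed immersions. By induction the contributions of the smaller orbit closures agree. So those of $P$ agree as well. ∎
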